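\documentclass[10pt,a4paper]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Po}{\operatorname{Po}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\title{The Location of the Satisfiability Threshold\\ for Power Law Distributed Random SAT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In power law random $k$-SAT, the frequencies of the variables follow a power law with exponent $\beta$. For $\beta>(2k-1)/(k-1)$, such formulas are known to be satisfiable at small constant clause-variable ratios and unsatisfiable at large ones. For $k\ge3$, a wide gap separates the two bounds.

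We close this gap. For every $k\ge3$ and every $\beta>(2k-1)/(k-1)$, we give an exact variational formula for the threshold. For the standard power law with fixed $\beta>2$ and growing $k$, the threshold equals
\[
2^k\ln2-(1+o(1))\,\frac{(\beta-1)^2}{2(\beta-2)\ln2}\cdot\frac{2^{k/(\beta-1)}}{k}.
\]
We also show that the survey propagation prediction, which is exact for uniform random $k$-SAT, fails whenever $(2k-1)/(k-1)<\beta\le5/2$.
\end{abstract}

\section{Introduction}

Random formulas are the standard way to study the typical behavior of propositional satisfiability. The first question about a random model is how many clauses $m$ it can carry on $n$ variables before it becomes unsatisfiable. This question has recently been answered for uniformly chosen variables. In industrial instances, however, a few variables occur far more often than the rest. We answer the question for the usual model of this phenomenon.

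\head{Uniform random SAT:}
Friedgut~\cite{Friedgut} proved that the transition is sharp. Coja-Oghlan and Panagiotou~\cite{COP16} located it at $m/n=2^k\ln2-\frac12(1+\ln2)+o_k(1)$. Statistical physics predicts that the threshold is the ratio at which the \emph{complexity} of a solution of the \emph{survey propagation} equation vanishes~\cite{MPZ}. Ding, Sly, and Sun~\cite{DSS} confirmed this for large $k$. In 2026, Carenini~\cite{Carenini} proved that a limiting threshold exists for every $k\ge3$ (see also~\cite{OAIlimit}), and Panchenko~\cite{PanSAT} expressed it through the M\'ezard--Parisi variational formula. Achlioptas and Vorobyev~\cite{AV} then proved the survey propagation prediction for every $k\ge3$.

\head{Power law random SAT:}
Ans\'otegui, Bonet, and Levy~\cite{ABL09} proposed to draw the variables from a power law. Friedrich, Krohmer, Rothenberger, Sauerwald, and Sutton~\cite{FKRSS} identified the critical exponent
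\[
\beta_k:=\frac{2k-1}{k-1}.
\]
For $\beta<\beta_k$, formulas are unsatisfiable at every constant ratio $m/n$. For $\beta>\beta_k$, they proved satisfiability below an unspecified small constant, and unsatisfiability above a constant obtained by the single-flip method. They asked whether a sharp threshold in $m/n$ exists and can be derived analytically, and suggested $k\to\infty$ as a more tractable case.

Friedrich and Rothenberger~\cite{FR18} later gave a criterion for sharpness. It applies when $\beta>\beta_k+1$ and does not locate the transition. For $k=2$ and $\beta>3$, the threshold is known~\cite{ABL17,FR19}. For $k\ge3$, we are not aware of any result that determines it, even to leading order in $k$.

\head{Our results:}
We describe a power law by the limiting distribution $W$ of its normalized weights, which we call its \emph{profile}. A \emph{survey} is a random bit $f$ that is revealed in finitely many stages. Its \emph{complexity} $\Sigma_r(f)$ is an explicit expectation that depends only on $k$, $W$, $r$, and $f$; see Definition~\ref{def:survey}. Put
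\begin{equation}\label{eq:rstar}
r^*=r^*(k,W):=\inf\{r\ge0:\ \Sigma_r(f)<0\text{ for some survey }f\}.
\end{equation}
Our first theorem replaces both constants of~\cite{FKRSS} by this one number.\footnote{As in~\cite{FKRSS}, \emph{with high probability} (w.h.p.) means with probability $1-O(n^{-c})$ for some $c>0$.}

\begin{restatable*}{theorem}{thmexact}\label{thm:exact}
Let $k\ge3$, and let $\Phi$ be a power law random $k$-SAT formula with exponent $\beta>\beta_k$, profile $W$, and $m/n\to r$. If $r<r^*$, then $\Phi$ is satisfiable w.h.p. If $r>r^*$, then $\Phi$ is unsatisfiable w.h.p.
\end{restatable*}

In Section~\ref{sec:large} we evaluate the threshold for long clauses. The single-flip bound of~\cite{FKRSS} turns out to be correct in its first two terms.

\begin{restatable*}{theorem}{thmlarge}\label{thm:large}
Fix $\beta>2$ and consider the concrete power law $p_i\propto i^{-1/(\beta-1)}$. As $k\to\infty$,
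\[
r^*=2^k\ln2-(1+o(1))\,\frac{(\beta-1)^2}{2(\beta-2)\ln2}\cdot\frac{2^{k/(\beta-1)}}{k}.
\]
\end{restatable*}

Survey propagation corresponds to surveys of depth one. In view of~\cite{AV}, one might expect it to locate the threshold here as well. Section~\ref{sec:sp} refutes this on an interval of exponents that is nonempty for every $k\ge4$.

\begin{restatable*}{theorem}{thmsp}\label{thm:sp}
Let $\beta_k<\beta\le5/2$. For every $0<r\le r^*$, every nontrivial solution of the survey propagation equation~\eqref{eq:sp} has strictly positive complexity. In particular, any ratio at which such a complexity vanishes lies strictly above the threshold.
\end{restatable*}

\head{Techniques:}
Theorem~\ref{thm:exact} is the power law counterpart of~\cite{PanSAT} and has the same outline. Section~\ref{sec:upper} uses the interpolation method~\cite{FL,PT}. Section~\ref{sec:lower} combines the cavity scheme of~\cite{ASS} with two ideas from OpenAI's proof of the M\'ezard--Parisi formula~\cite{OAIMP}: Poisson perturbations that select a tree of replicas, and a shift of its branching levels. Another proof of that formula is in~\cite{PanMP}. We give a complete argument for our model.

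Section~\ref{sec:sat} builds on the deletion argument of~\cite{OAI3,PanSAT} and on the replacement of short clauses by long ones~\cite{Friedgut,CareniniWindow}. That argument deletes variables and controls moments of order below two. We delete clauses, which lets the order grow linearly in $k$. The resulting estimate is strong enough to repair a second moment calculation that fails by an exponential factor, and this gives Theorem~\ref{thm:large}.

\section{The Model and Preliminaries}

Throughout, $k\ge3$. The variables $i\in[n]$ have weights $w_i>0$ with $\sum_iw_i=n$, and $p_i=w_i/n$. A \emph{random literal} picks variable $i$ with probability $p_i$ and gives it a fair sign. A \emph{relaxed clause} is a tuple of independent random literals, of length $k$ unless stated otherwise. It is \emph{proper} if its variables are distinct. The formula $\Phi$ consists of $m$ independent relaxed clauses, each conditioned on being proper. Assignments are vectors $\sigma\in\{\pm1\}^n$.

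\begin{definition}[Power Law]
Let $\beta>2$, and let $W>0$ be a random variable with $\E W=1$ and $\Pr[W\ge w]=\Theta(w^{1-\beta})$ as $w\to\infty$. The weights follow a power law with exponent $\beta$ and profile $W$ if their empirical distribution converges weakly to that of $W$, and $|\{i:w_i\ge w\}|=O(nw^{1-\beta})$ uniformly in $n$ and $w$.
\end{definition}

Put $\theta=\frac{\beta-2}{\beta-1}$. Then $p_{\max}=O(n^{-\theta})$, and $\frac1n\sum_iw_i^s\to\E W^s$ for $0<s<\beta-1$. The condition $\beta>\beta_k$ is equivalent to $\theta>1/k$, and to $(k-1)(\beta-2)>1$. The \emph{concrete} power law $p_i\propto i^{\theta-1}$ has $w_i\ge\theta$ and the profile $\Pr[W\ge w]=(w/\theta)^{1-\beta}$, $w\ge\theta$. The general power laws of~\cite{FKRSS} fix the weights only up to constant factors. For them, every subsequence has a further subsequence with a profile, and Theorem~\ref{thm:exact} applies along it.

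\head{Poisson formulas.}
Let relaxed clauses arrive at rate one. We write $\Psi_t$ for the clauses present at time $t$, and $\Phi_t$ for the proper ones among them, which arrive at rate $1-o(1)$. Let $V(F)$ be the least number of clauses of $F$ that an assignment violates, and put $e_n(r)=\E V(\Psi_{rn})/n$.

One clause changes $V$ by at most one. Hence $e_n$ is nondecreasing and $1$-Lipschitz. For $m/n\to r$, coupling and Azuma's inequality give
\begin{equation}\label{eq:azuma}
\E V(\Phi)=ne_n(r)+o(n),\qquad \Pr\big[|V(\Phi)-\E V(\Phi)|\ge t\big]\le2e^{-t^2/(2m)}.
\end{equation}
A union bound over all assignments shows that $\liminf e_n(r)>0$ for $r>2^k\ln2$. We refer to~\cite{LP} for the Mecke formula and the Harris inequality for Poisson processes.

\head{Hierarchies and surveys.}
A \emph{hierarchy} of depth $L\ge1$ consists of exponents $0=\zeta_0<\zeta_1<\dots<\zeta_L=1$ and a random path $\omega=(\omega_0,\dots,\omega_L)$ with standard Borel coordinates. We say that $\omega_l$ is revealed at level $l$, and write $\E_l$ for the expectation given $\omega_0,\dots,\omega_l$. For a bounded function $A(\omega)\ge0$, define
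\[
A_L=A,\qquad A_{l-1}=\big(\E_{l-1}A_l^{\zeta_l}\big)^{1/\zeta_l},\qquad \M(A)=\ln A_0 .
\]
The map $\M$ is monotone and commutes with decreasing limits. Moreover, $\M(AA')=\M(A)+\M(A')$ if $A$ and $A'$ depend on independent components of the path.

A factor $Z>0$ defines a \emph{tilted} hierarchy, in which the conditional law of $\omega_l$ is reweighted by $(Z_l/Z_{l-1})^{\zeta_l}$ for every $l\ge1$. Backward induction shows that its map $\M^Z$ satisfies
\begin{equation}\label{eq:tilt}
\M^Z(A)=\M(ZA)-\M(Z).
\end{equation}

\begin{definition}[Survey, Complexity]\label{def:survey}
A survey is a hierarchy together with a function $f(\omega)\in\{0,1\}$. Copies of $f$ use independent paths, whose $l$-th coordinates are revealed together. Given $W$, let $d^+,d^-\sim\Po(krW/2)$ be independent; all three are revealed at level $0$. With distinct copies of $f$, put
\[
Q^\pm=\sum_{c=1}^{d^\pm}\prod_{j=1}^{k-1}f^\pm_{c,j},\qquad
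\Sigma_r(f)=\E\M\big(\one[\min(Q^+,Q^-)=0]\big)-(k-1)r\,\E\M(1-f_1\cdots f_k).
\]
We require of a survey that the last expectation is finite.
\end{definition}

One may read $f=1$ as ``this literal is forced to be false''. Then $Q^+$ and $Q^-$ count the clauses that demand either value of a new variable. The first term is the cost of avoiding a conflict at that variable, and the second accounts for the cost of satisfying a clause.

\head{Trees.}
A \emph{tree} on a finite set of labels is either a single leaf, with $u(T)=L$, or has the form $T=(u;T_1,\dots,T_c)$. In the second case, the $T_b$ are $c\ge2$ unordered trees on the parts of a partition of the labels, and $0\le u=u(T)<\min_bu(T_b)$. We call this a \emph{branch point} of level $u$ and degree $c$.

A tree $S$ prescribes how to sample one path $\omega^e$ for each label $e$. At a branch point of level $u$, the paths share their coordinates up to $\omega_u$, and the $c$ groups then continue conditionally independently. Let $\langle\cdot\rangle_S$ and $\Var_S$ be the resulting expectation and variance given $\omega_0$. For a tree $S$ on $[a]$, put
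\[
N(S)=\prod_{\text{branch points }(u,c)}\ \prod_{i=1}^{c-1}(\zeta_u-i\zeta_{u+1}),\qquad P(S)=\frac{|N(S)|}{(a-1)!}.
\]

We derive identities for $\M$ by passing to \emph{integer exponents}. Keep the law of the path fixed, and regard $\zeta_l=\nu_{l+1}\cdots\nu_L$, $0\le l\le L$, as functions of free variables $\nu_1,\dots,\nu_L$. The recursion becomes $A_{l-1}^{\zeta_{l-1}}=(\E_{l-1}A_l^{\zeta_l})^{\nu_l}$. Suppose that $A$ is a polynomial in some parameters, with bounded coefficients and constant term one. Then the Taylor coefficients of $e^{\zeta_0\M(A)}$ at the origin are polynomials in the $\nu_l$. Those of $\M(A)$ are polynomials in $\nu_2,\dots,\nu_L$ divided by $\zeta_1$.

It suffices to check an identity between rational functions for large integers $\nu_l$. In that case, sample paths $\omega^\alpha$ along the \emph{full tree}, in which every vertex of level $l-1$ has $\nu_l$ children. The recursion gives
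\begin{equation}\label{eq:integer}
e^{\zeta_0\M(A)}=\E_0\prod_{\text{leaves }\alpha}A(\omega^\alpha).
\end{equation}
At a vertex of level $u$, there are $\zeta_u\zeta_{u+1}^{-c}\prod_{i=1}^{c-1}(\zeta_u-i\zeta_{u+1})$ ordered choices of $c\ge1$ distinct children. The prefactors telescope, so exactly $\zeta_0N(S)$ tuples of distinct leaves have shape $S$.

\begin{lemma}\label{lem:expand}
For every $a$, $P$ is a probability distribution on the trees on $[a]$, and these distributions are consistent under restriction to subsets of the labels. If $\psi\ge0$ and $\sup\psi<1$, then
\[
\M(1-\psi)=-\sum_{a\ge1}\frac1a\sum_{S\text{ on }[a]}P(S)\,\big\langle\psi(\omega^1)\cdots\psi(\omega^a)\big\rangle_S .
\]
\end{lemma}

\begin{proof}
By~\eqref{eq:integer}, the coefficient of $(-t)^a/a!$ in $e^{\zeta_0\M(1-t\psi)}$ is $\zeta_0\sum_SN(S)\langle\prod_e\psi(\omega^e)\rangle_S$. This identity extends to all exponents. Differentiating at $\zeta_0=0$ gives the Taylor series of $\M(1-t\psi)$. For increasing exponents, $N(S)$ has sign $(-1)^{a-1}$, and constant $\psi$ shows that $\sum_SP(S)=1$. The series therefore has radius of convergence above one. It represents the function on $[0,1]$, where the latter is real analytic.

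For integer exponents, $N(S)/\sum_{S'}N(S')$ is the law of the shape of $a$ random distinct leaves. Its consistency is a rational identity, and so passes to $P$.
\end{proof}

\section{Negative Complexity Forces Many Violated Clauses}\label{sec:upper}

We first show that a survey of negative complexity certifies unsatisfiability. To do so, we gradually replace literals by copies of the survey.

\begin{lemma}\label{lem:upper}
If $\Sigma_r(f)<0$ for some survey $f$, then $\liminf e_n(r)>0$.
\end{lemma}

\begin{proof}
Fix $y>0$ and $B>1$, and put $b=yB$. We add a level $L+1$ that reveals a uniform assignment $\sigma$, and let $\M'$ use the exponents $\zeta_1/B,\dots,\zeta_L/B,1$. If $A$ does not depend on $\sigma$, then $\M'(A^B)=B\M(A)$.

A constraint of type $j$ is a product $\psi$ of $k$ bits. Of these, $j$ indicate that a random literal, revealed at level $0$, is false under $\sigma$. The others are fresh copies of $f$. For $t\in[0,1]$, take independent Poisson numbers of constraints of types $k$, $1$, and $0$, with means $trn$, $(1-t)krn$, and $t(k-1)rn$. Let $G(t)=\E\M'(\prod_\psi e^{-b\psi})$.

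By~\eqref{eq:tilt} and Lemma~\ref{lem:expand}, one more constraint of type $j$ changes $G(t)$ by
\[
-\sum_{a\ge1}\frac{(1-e^{-b})^a}{a}\sum_{S\text{ on }[a]}P(S)\,\E\big\langle R^j\rho_S^{k-j}\big\rangle_S .
\]
Here the bracket refers to the tilted hierarchy, $R$ is the probability that a random literal is false under all $a$ assignments, and $\rho_S=\E\langle\prod_ef(\omega^e)\rangle_S$. Since $R^k-kR\rho^{k-1}+(k-1)\rho^k\ge0$ for $R,\rho\ge0$, we get $G'\le0$.

At the two ends,
\begin{align*}
G(1)&\ge-n\ln2-bne_n(r)+(k-1)rnB\,\E\M(1-f_1\cdots f_k),\\
G(0)&=\sum_i\E\M'\big(\tfrac12e^{-bQ_i^+}+\tfrac12e^{-bQ_i^-}\big)\le B\sum_i\E\M\big(e^{-y\min(Q_i^+,Q_i^-)}\big),
\end{align*}
where $Q_i^\pm$ is defined like $Q^\pm$ with $W=w_i$. The last summand is a Lipschitz function of $w_i$. Divide by $Bn$, and let $B\to\infty$ and then $n\to\infty$. This gives
\[
-y\liminf e_n(r)\le\E\M\big(e^{-y\min(Q^+,Q^-)}\big)-(k-1)r\,\E\M(1-f_1\cdots f_k).
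\]
As $y\to\infty$, the right side decreases to $\Sigma_r(f)$. It is therefore negative for some finite $y$.
\end{proof}

\section{Nonnegative Complexity Leaves Few Violated Clauses}\label{sec:lower}

This section proves the converse of Lemma~\ref{lem:upper}.

\begin{lemma}\label{lem:lower}
If $\Sigma_r(f)\ge0$ for all surveys $f$, then $e_n(r)\to0$.
\end{lemma}

Fix $b>0$. Let $H(\sigma)$ count the clauses of $\Psi_{rn}$ that $\sigma$ violates, and put $Z_n=\sum_\sigma e^{-bH(\sigma)}$. Since $\E\ln Z_n\le n\ln2-bne_n(r)$ and $b$ is arbitrary, it suffices to show
\begin{equation}\label{eq:goal}
\liminf\tfrac1n\E\ln Z_n\ge0 .
\end{equation}
For this purpose we may take independent copies $W_1,W_2,\dots$ of $W$, put $s_n=\sum_{i\le n}W_i$ and $p_i=W_i/s_n$, and use $\Po(rs_n)$ clauses. Indeed, after sorting, the old and the new vector $p$ almost surely have $\ell^1$-distance $o(1)$. The two formulas can thus be coupled so that they differ in $o(n)$ clauses in expectation.

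Our plan is to build a survey from the formula itself. This requires that different variables behave like independent copies, which we enforce by a small perturbation.

\head{The perturbation.}
Let $L$ be large. Put $\eta=L^{-1/4}$, $\delta=(1-\eta)/(L-1)$, and $\zeta_l=\eta+(l-1)\delta$ for $l\ge1$. The formula is revealed at level $0$, and a uniform assignment $\sigma$ at level $L$.

Let $S$ be a tree on $[a]$ with $u(S)\ge1$, and let $\|t\|_1\le1/2$. A \emph{probe} of type $(S,t)$ is the factor
\[
A=1+\sigma_i\sum_{e=1}^at_e\prod_{l=1}^L\xi_{e,l}.
\]
The index $i\sim p$ is revealed at level $0$, and the signs $\xi_{e,l}$ at level $l$. Call two labels equivalent at level $l$ if their paths in $S$ share the coordinate $\omega_l$. The signs are uniform, subject to having product one on each class at each level.

Enumerate the types with rational $t$, and take $\Po(\lambda2^{-h})$ independent probes of the $h$-th type. Let $G_n=\M(2^ne^{-bH}\prod A)$, with the product over these probes. Then $|\E G_n-\E\ln Z_n|\le\lambda\ln2$. In the rest of this section, $\M_n$, $\E_l$, and $\langle\cdot\rangle_S$ refer to the hierarchy tilted by $e^{-bH}\prod A$. For a set $I$ of labels, put $R_I=\sum_ip_i\prod_{e\in I}\sigma_i^e$.

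\begin{lemma}\label{lem:conc}
For every $a$ there is a constant $C_a$ such that, for $\lambda\ge\lambda_0(a,L)$ and all $n$,
\[
\sum_{S\text{ on }[a]}P(S)\,\E\Var_S(R_{[a]})\le C_aL^{-1/4}.
\]
\end{lemma}

\begin{proof}
Implicit constants depend only on $a$. Define vectors $\mu^T\in[-1,1]^n$ by $\mu^T=\sigma$ for a leaf, and by the coordinatewise product $\mu^T=\prod_b\E_u\mu^{T_b}$ for $T=(u;T_1,\dots,T_c)$. Put $\mu^T_l=\E_l\mu^T$. For random vectors and matrices we use the norms $\|\mu\|^2=\E\sum_ip_i\mu(i)^2$ and $\|K\|^2=\E\sum_{i,j}p_ip_jK(i,j)^2$. We also write $\overline K=\E\sum_{i,j}p_ip_jK(i,j)$.

\emph{Step 1: An identity.}
Let $A,A'$ be fresh probes of types $(S,t),(S',t')$ at indices $i,j$. For rational $t'$, adding $A'$ changes the law of the perturbation by $o(1)$ in total variation as $\lambda\to\infty$. Since $|\M_n(A)|\le\ln2$, equation~\eqref{eq:tilt} gives
\[
\E\big[\M_n(AA')-\M_n(A')-\M_n(A)\big]\to0\qquad\text{uniformly in }n.
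\]
Every derivative of the left side in $(t,t')$ is bounded independently of $n$ and $\lambda$. By the Arzel\`a--Ascoli theorem, its Taylor coefficients tend to zero too. So $\E\,c(S,S')\to0$, where $c(S,S')$ is the coefficient of $\prod_et_e\prod_et'_e$ in $\M_n(AA')$.

We compute this coefficient for integer exponents, keeping the tilted law fixed. Let $Y_S(i)$ be the sum of $\prod_e\sigma_i^{\alpha_e}$ over all tuples of leaves of shape $S$. A multilinear term in the expansion of $\prod_\alpha A(\omega^\alpha)$ places some of the labels on distinct leaves. Its signs average to one if, at every level, each class is either absent or placed entirely below one vertex of that level. Otherwise they average to zero.

At level $1$ there is only one class, so either no label or all labels are placed. In the second case, their shape $\tilde S$ satisfies $\tilde S\succeq S$, meaning that no two labels separate earlier in $\tilde S$ than in $S$. Taking the logarithm of~\eqref{eq:integer}, we obtain
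\[
c(S,S')=\frac1{\zeta_0}\sum_{\tilde S\succeq S,\ \tilde S'\succeq S'}\Cov_0\big(Y_{\tilde S}(i),Y_{\tilde S'}(j)\big).
\]
By M\"obius inversion, $\Cov_0(Y_S(i),Y_{S'}(j))/\zeta_0$ is a fixed integer combination of such coefficients.

For a vertex of level $l\le u(T)$, let $U_l^T(i)$ be the average of $\prod_e\sigma_i^{\alpha_e}$ over the tuples of shape $T$ below it. Its conditional mean is $\mu_l^T(i)$. Put $K_l^{T,T'}(i,j)=\zeta_l\Cov_l(U_l^T(i),U_l^{T'}(j))$. Then $K_L=0$, and the following recursions hold. If $l<\min(u(T),u(T'))$, then
\begin{equation}\label{eq:R1}
K_l^{T,T'}=\E_lK_{l+1}^{T,T'}+\zeta_{l+1}\Cov_l\big(\mu^T_{l+1},\mu^{T'}_{l+1}\big).
\end{equation}
If $T=(l;T_1,\dots,T_c)$ and $l<u(T')$, then
\begin{equation}\label{eq:R2}
K_l^{T,T'}(i,j)=\sum_bK_l^{T_b,T'}(i,j)\prod_{b'\ne b}\mu_l^{T_{b'}}(i),
\end{equation}
and symmetrically in the other argument. If $S=(l;T,T)$ and $S'=(l;T',T')$, with relabelled copies, then
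\begin{equation}\label{eq:R3}
K_l^{S,S'}(i,j)=4\mu_l^T(i)\mu_l^{T'}(j)K_l^{T,T'}(i,j)+\frac{2K_l^{T,T'}(i,j)^2}{\zeta_l-\zeta_{l+1}} .
\end{equation}
To check these, note that the $\nu=\zeta_l/\zeta_{l+1}$ children of a vertex are conditionally independent and identically distributed. Let $\Gamma$ be the covariance of $U^T_{l+1}(i)$ and $U^{T'}_{l+1}(j)$ at one child, given the parent. Then $K_l=\zeta_l\Gamma/\nu=\zeta_{l+1}\Gamma$, and~\eqref{eq:R1} is the law of total covariance. In~\eqref{eq:R2}, a term contributes only if the child used by $T'$ is one of those used by $T$. In~\eqref{eq:R3}, the two averages over pairs of distinct children have covariance $4\mu_l^T(i)\mu_l^{T'}(j)\Gamma/\nu+2\Gamma^2/(\nu(\nu-1))$.

Call two trees \emph{disjoint} if they have no branching level in common. We only need $K$ for disjoint $T,T'$, and for the pairs $S,S'$ built from them in~\eqref{eq:R3}. For these pairs the recursions express $K$ as a rational function of the exponents, and we use them to define $K$ for our actual exponents. In the integer case, $\Cov_0(Y_S,Y_{S'})/\zeta_0=N(S)N(S')K_0^{S,S'}$. The right side therefore equals the above combination of coefficients for the actual exponents as well. Since $N(S)N(S')\ne0$, we conclude that for every such pair with $u(S),u(S')\ge1$,
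\begin{equation}\label{eq:ident}
\overline{K_0^{S,S'}}\to0\qquad\text{as }\lambda\to\infty,\text{ uniformly in }n.
\end{equation}

\emph{Step 2: Disjoint trees are almost uncorrelated.}
Iterate~\eqref{eq:R1} over any range of levels. The covariance terms then sum to at most one in absolute value in each entry, by Cauchy--Schwarz and the orthogonality of martingale increments. Together with~\eqref{eq:R2}, this shows that $K_l^{T,T'}$ has entries $O(1)$ for disjoint $T,T'$.

Let $v=\min(u(T),u(T'))\ge1$. For $1\le l<v$, the pair in~\eqref{eq:R3} thus satisfies
\[
\overline{K_0^{S,S'}}=-\frac2\delta\|K_l^{T,T'}\|^2+O(1).
\]
By~\eqref{eq:ident}, $\|K_l^{T,T'}\|=O(\sqrt\delta)$ for large $\lambda$. This also holds for $l=v$, by~\eqref{eq:R2} or $K_L=0$. Now~\eqref{eq:R1} gives
\[
\Cov_l(\mu_v^T,\mu_v^{T'})=\sum_{l<h\le v}\zeta_h^{-1}\,\E_l\big[K^{T,T'}_{h-1}-K^{T,T'}_h\big].
\]
After collecting terms, the coefficients of the $K_h$ have total absolute value at most $2/\eta$. Using~\eqref{eq:ident} for the pair $T,T'$ itself when $l=0$, we find
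\begin{equation}\label{eq:cov}
\big\|\Cov_l(\mu_v^T,\mu_v^{T'})\big\|=O(L^{-1/4})\quad(1\le l\le v),\qquad
\overline{\Cov_0(\mu_v^T,\mu_v^{T'})}=O(L^{-1/4}).
\end{equation}

\emph{Step 3: Shifting the tree.}
Call $S$ \emph{good} if the levels of its branch points are at least $2$ and differ pairwise by at least $2$. A tree with $g$ branch points has $P(S)=O(L^{-g})$ if $u(S)\ge1$, and $P(S)=O(\eta L^{1-g})$ otherwise. So the trees that are not good have total mass $O(L^{-1/4})$.

For a subtree $T$ of a good tree, let $T^-$ arise by lowering every branching level by one, and put $\eps(T)=\|\mu^T-\mu^{T^-}\|$. The trees $T$ and $T^-$ are disjoint, and $\mu^{T^-}$ is determined at level $v=u(T^-)$. Hence~\eqref{eq:cov} also holds for $\Cov_l(\mu^T,\mu^T)$, with an additional error $\eps(T)$.

Reveal the paths of $S$ one edge at a time, starting from the root. The first increment of the Doob martingale of $R_{[a]}$ is $\sum_ip_i(\mu^S-\mu_0^S)(i)$. An edge from a branch point of level $l$ to a subtree $T$ contributes $\sum_ip_iz_i(\mu^T-\mu_l^T)(i)$, where the $z_i\in[-1,1]$ are already known. The second moment of this increment is at most $\|\Cov_l(\mu^T,\mu^T)\|$. Therefore
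\[
\E\Var_S(R_{[a]})\le O(L^{-1/4})+\sum_{\text{subtrees }T}\eps(T).
\]
Finally, $\eps$ vanishes on leaves, and for $T=(u;T_1,\dots,T_c)$ we have
\[
\eps(T)\le\sum_b\big(\eps(T_b)+\|\mu_u^{T_b}-\mu_{u-1}^{T_b}\|\big).
\]
With $T_b$ fixed, the last norm sums over $u$ to at most $\sqrt L$, again by orthogonality. Since $P(S)=O(L^{-g})$, the terms $\eps(T)$ contribute $O(L^{-1/2})$ on average.
\end{proof}

\begin{corollary}\label{cor:decouple}
Let $g\colon\{\pm1\}^d\to(0,1]$, and let $i_1,\dots,i_d\sim p$ be independent and revealed at level $0$. In $\E\M_n(g(\sigma_{i_1},\dots,\sigma_{i_d}))$, let each of the $d$ arguments use its own copy of the tilted hierarchy, the copies being independent given level $0$. The resulting change tends to zero, uniformly in $n$, as first $\lambda\to\infty$ and then $L\to\infty$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:expand} to $\psi=1-g$. The series converges geometrically, so it suffices to treat one value of $a$. Expand $\psi$ into monomials and average over the indices. We obtain a fixed linear combination of terms $\langle\prod_{j\le d}R_{I_j}\rangle_S$. With independent copies, these become $\prod_j\langle R_{I_j}\rangle_S$. The difference is at most $\sum_j\Var_S(R_{I_j})^{1/2}$. Lemma~\ref{lem:conc} and the consistency of $P$ complete the proof.
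\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lower}]
Let $\psi$ indicate that a fresh relaxed clause is violated. Let $H^\pm$ count the violated clauses among $d^\pm$ fresh relaxed clauses of length $k-1$. We claim that for fixed $L$ and $\lambda$,
\begin{equation}\label{eq:cavity}
\E G_{n+1}-\E G_n=\E\M_n\big(e^{-bH^+}+e^{-bH^-}\big)-(k-1)r\,\E\M_n(e^{-b\psi})+o(1).
\end{equation}
Condition on the weights, with $W_{n+1}=w$. In the larger formula, the clauses that avoid variable $n+1$ have mean number
\[
rs_n^k(s_n+w)^{1-k}=rs_n-(k-1)rw+o(1).
\]
Those that contain it once, with a given sign, have mean number $krw/2+o(1)$. With probability $1-o(1)$, no other clause and no probe involves it. By~\eqref{eq:tilt}, summing over its two values gives the first term of~\eqref{eq:cavity}. Raising the mean number of old clauses to $rs_n$ gives the second term, since the derivative with respect to this mean is $\E\M_n(e^{-b\psi})$. In both terms we may use the hierarchy with mean $rs_n$, because the Poisson laws involved are at total variation distance $o(1)$. All errors are $O(1+w)$ and vanish as $s_n\to\infty$. Dominated convergence proves~\eqref{eq:cavity}.

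Fix $\eps>0$. The first integrand in~\eqref{eq:cavity} is at most $\ln2+b(d^++d^-)$ in absolute value, so we may truncate $d^\pm$ and apply Corollary~\ref{cor:decouple}. For suitable $L$ and $\lambda$, giving every literal its own copy of the hierarchy changes the right side of~\eqref{eq:cavity} by at most $\eps$.

Now fix the level-$0$ data of the perturbed formula, and define a survey as follows. Level $0$ reveals a random literal, and the later levels follow the tilted hierarchy. Level $L$ also reveals a coin with success probability $\gamma=(1-e^{-b})^{1/k}$. Let $f=1$ if the literal is false and the coin succeeds.

Since $\zeta_L=1$, we may average the coins first. This turns $1-f_1\cdots f_k$ into $e^{-b\psi}$. It turns $\one[\min(Q^+,Q^-)=0]$ into at most
\[
(1-\gamma^{k-1})^{H^+}+(1-\gamma^{k-1})^{H^-}\le e^{-bH^+}+e^{-bH^-}.
\]
The decoupled expression is thus at least $\E\Sigma_r(f)\ge0$. Hence $\liminf(\E G_{n+1}-\E G_n)\ge-\eps$. Summing over $n$ and letting $\eps\to0$ proves~\eqref{eq:goal}.
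\end{proof}

The function $\limsup e_n$ is continuous and nondecreasing, and it vanishes at zero. Lemmas~\ref{lem:upper} and~\ref{lem:lower} therefore have the following consequence.

\begin{corollary}\label{cor:energy}
We have $r^*\le2^k\ln2$. If $r\le r^*$, then $e_n(r)\to0$ and every survey satisfies $\Sigma_r(f)\ge0$. If $r>r^*$, then $\liminf e_n(r)>0$.
\end{corollary}

\section{Ratios Below the Threshold are Satisfiable}\label{sec:sat}

So far we have only used $\beta>2$. The condition $\beta>\beta_k$ enters when we remove the last $o(n)$ violated clauses. Our goal is the following statement from the introduction.

\thmexact

Choose $s<\min(2,\beta-1)$ such that $\chi:=(k-1)(s-1)>1$, and put
\[
M_s=2\E W^s,\qquad D=(3k2^k)^{k/(k-1)}M_s^{k/\chi},\qquad \bar t=2^kn .
\]
Let $\tau_j$ be the first time at which $V(\Phi_t)>j$, capped at $\bar t$.

\begin{lemma}\label{lem:delete}
Let $1<q<\chi$. For large $n$ and all $1\le J\le n$,
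\[
\E[\tau_J-\tau_0]\le C\,D\,\bar t^{\,1/q}J^{1-1/q},
\]
where $C$ depends only on $q$ and $\min(1,\chi-q)$.
\end{lemma}

\begin{proof}
Fix $0\le j<n$ and a proper clause $c=\ell_1\vee\dots\vee\ell_k$. Let $Z$ be the set of assignments that violate $c$. Call a multiset $F$ of clauses \emph{alive} if some $\sigma\in Z$ violates at most $j$ of them, and \emph{dead} otherwise. For alive $F$, let $\Lambda$ be the time until freshly arriving proper clauses kill it, and put $\lambda(F)=\E\Lambda$. Then $\lambda(F)\ge1$, and a union bound gives $\lambda(F)=O(n)$.

To survive several consecutive time intervals, $F$ must survive the clauses of each one separately. This gives $\lambda\le g/\Pr[\Lambda\le g]$ and $\Pr[\Lambda>2i\lambda]\le2^{-i}$. Hence
\begin{equation}\label{eq:life}
\Pr[\Lambda\le g]\le g/\lambda,\qquad\E\Lambda^{q-1}\le C\lambda^{q-1}.
\end{equation}
By the strong Markov property, we also have
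\begin{equation}\label{eq:occupy}
\E\int_0^\infty\one[\Phi_t\text{ is alive and }\lambda(\Phi_t)\le z]\,dt\le z .
\end{equation}

\emph{Step 1: Short clauses.}
We claim that $\Po(d)$ relaxed clauses of length $k-1$ kill $F$ with probability at most $6dy^{k-1}$, where $y=\lambda(F)^{-1/k}$.

Consider an alive $F'\supseteq F$. If the best assignments in $Z$ violate exactly $j$ of its clauses, let $x$ be the probability that a random literal is false under all of them. Otherwise put $x=0$. One short clause kills $F'$ with probability $x^{k-1}$. Proper clauses kill it at a rate $\kappa\ge(x-kp_{\max})_+^k$. As $p_{\max}=o(n^{-1/k})$, we have $kp_{\max}\le y/k$ for large $n$. So $x\le(1+1/k)\max(\kappa^{1/k},y)$, and
\[
x^{k-1}\le3\kappa/y+3y^{k-1}.
\]
Put $g=3d/y$. Let $\varphi(v)$ be the probability that $F$ is killed by $\Po(vd)$ short clauses together with the proper clauses of an interval of length $(1-v)g$. Then $\varphi'(v)=\E[\one_{\rm alive}(dx^{k-1}-g\kappa)]\le3dy^{k-1}$. By~\eqref{eq:life}, also $\varphi(0)\le3dy^{k-1}$. The claim follows.

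\emph{Step 2: The effect of one clause.}
Let $X_c$ be the decrease of $\tau_j$ when $c$ is added at time zero. Let $B_t$ be the event $V(\Phi_t)\le j<V(\Phi_t\wedge c)$, so that
\[
X_c^q=q\int_0^{\bar t}\one_{B_t}\,(\tau_j-t)^{q-1}\,dt .
\]
On $B_t$, every assignment with at most $j$ violations lies in $Z$. So $\Phi_t$ is alive, and $\tau_j-t$ is at most its remaining lifetime.

Let $F_t$ consist of the clauses of $\Phi_t$ that contain none of $\bar\ell_1,\dots,\bar\ell_k$. Only these can be violated on $Z$, so $\lambda(F_t)=\lambda(\Phi_t)$. Let $F_t^h$ consist of the clauses that contain $\bar\ell_h$ and no other $\bar\ell_{h'}$, with $\bar\ell_h$ removed. On $B_t$, all $k$ multisets $F_t\cup F_t^h$ are dead. Otherwise we could take a witness in $Z$ and make $\ell_h$ true. The result would satisfy $c$ and violate at most $j$ clauses of $\Phi_t$.

The multisets $F_t,F_t^1,\dots,F_t^k$ are independent. Moreover, $F_t^h$ is dominated by $\Po(k2^{k-1}w_{|\ell_h|})$ relaxed clauses of length $k-1$, where $|\ell|$ denotes the variable of $\ell$. By Step~1 and $\min(1,z)\le z^{s-1}$,
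\[
\Pr[B_t\mid F_t]\le\min\big(1,\ b_c\,\lambda(F_t)^{-\chi}\big),\qquad b_c=\prod_{h=1}^k(3k2^kw_{|\ell_h|})^{s-1}.
\]
We split according to $2^i\le\lambda(F_t)<2^{i+1}$ and use~\eqref{eq:life} and~\eqref{eq:occupy}. This gives $\E X_c^q\le C\sum_{i\ge0}2^{iq}\min(1,b_c2^{-i\chi})$. Let $\pi(c)$ be the arrival rate of $c$. Since $\sum_c\pi(c)\le1$ and $\sum_c\pi(c)b_c\le D^\chi$, we obtain
\[
\sum_c\pi(c)\,\E X_c^q\le C\sum_{i\ge0}2^{iq}\min\big(1,(D/2^i)^\chi\big)\le C'D^q .
\]

\emph{Step 3: Summation.}
Suppose that $\tau_{j+1}>\tau_j$. Some assignment violates exactly $j+1$ of the clauses that arrive before $\tau_{j+1}$. Deleting any one of these raises $\tau_j$ to at least $\tau_{j+1}$. Hence $(j+1)(\tau_{j+1}-\tau_j)^q$ is at most the sum, over all arrivals in $[0,\bar t]$, of the $q$-th power of the gain from deleting that arrival. A clause has the largest effect if it arrives at time zero, so the Mecke formula gives
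\[
(j+1)\,\E(\tau_{j+1}-\tau_j)^q\le C'\bar tD^q .
\]
Take $q$-th roots and sum over $j<J$.
\end{proof}

\begin{corollary}\label{cor:repair}
If $r<2^k$ and $\limsup e_n(r)\le\eps$ with $0<\eps\le1/2$, then
\[
r^*\ge\limsup\E\tau_0/n\ge\liminf\E\tau_0/n\ge r-C\,D\,2^{k/q}(2\eps)^{1-1/q}.
\]
\end{corollary}

\begin{proof}
By~\eqref{eq:azuma} and Corollary~\ref{cor:energy}, $\Pr[\tau_0>r'n]\to0$ for every $r'>r^*$. This gives the first inequality. For $J=\lfloor2\eps n\rfloor$, concentration gives $\Pr[\tau_J\ge rn]\to1$, and Lemma~\ref{lem:delete} yields the last one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
The case $r>r^*$ follows from Corollary~\ref{cor:energy} and~\eqref{eq:azuma}.

Corollary~\ref{cor:repair} at the ratio $r^*$, with $\eps\to0$, gives $\E\tau_0/n\to r^*$. As $\tau_0/n$ is bounded and $\Pr[\tau_0>r'n]\to0$ for $r'>r^*$, it follows that $\tau_0/n\to r^*$ in probability.

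It remains to obtain a polynomial rate. Let $r<r_1<r_2<r_3<r^*$. The first $\lceil r_3n\rceil$ proper clauses are satisfiable with probability $1-o(1)$. By~\eqref{eq:azuma}, their value of $V$ has mean $O(\sqrt n)$ and is at most $J=\lceil n^{2/3}\rceil$ w.h.p. So $\tau_J\ge r_2n$ w.h.p. Lemma~\ref{lem:delete} and Markov's inequality now give $\tau_0>r_1n$ with probability $1-O(n^{-(1-1/q)/3})$. By time $r_1n$, at least $m$ proper clauses have arrived w.h.p.
\end{proof}

\section{The Single-Flip Bound is Tight for Long Clauses}\label{sec:large}

We now turn to the explicit location of the threshold.

\thmlarge

In this section $n\to\infty$ first. The asymptotic notation refers to $k\to\infty$ with $\beta$ fixed. The profile has density $\frac{\beta-1}{\theta}(w/\theta)^{-\beta}$ on $[\theta,\infty)$. Hence, whenever $t=k\ln2+o(1)$,
\begin{equation}\label{eq:laplace}
\E e^{-tW}=(1+o(1))\phi,\qquad\E[We^{-tW}]=O(\phi),\qquad\text{where }\phi:=\frac{\beta-1}{\theta\ln2}\cdot\frac{2^{-\theta k}}k .
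\end{equation}
The theorem states that $r^*=2^k(\ln2-(\frac12+o(1))\phi)$. We write $r=(2^k-1)\kappa$ and fix $s$ with
\[
\max(1,2\theta)<s<\min(2,\beta-1).
\]
This is possible because $(\beta-1)^2-2(\beta-2)=(\beta-2)^2+1>0$.

The next lemma is a second moment bound that favors solutions with few free variables. The idea of counting such atypical solutions goes back to~\cite{COP12}.

\begin{lemma}\label{lem:second}
There is $\gamma=\gamma(\beta)>0$ with the following property. Fix $\eps>0$ and let $\kappa=\ln2-(\frac12+\eps)\phi$. For large $k$ and then large $n$, the formula $\Psi_{rn}$ is satisfiable with probability at least $\exp(-\phi^24^{-\gamma k}n)$.
\end{lemma}

\begin{proof}
A clause \emph{supports} $i$ under $\sigma$ if exactly one of its positions is true, and this position holds variable $i$. Let $u(\sigma)$ be the number of unsupported variables. Write $\Psi=\Psi_{rn}$ and
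\[
X=\sum_{\sigma}\one[\sigma\text{ satisfies }\Psi]\,(1-2^{-k})^{-|\Psi|}\,2^{-u(\sigma)} .
\]
The first two factors form the likelihood ratio of a Poisson process of clauses satisfied by $\sigma$. In that process, the variables have independent $\Po(\lambda_i)$ numbers of supporting clauses, where $\lambda_i=\kappa kw_i$. Thus
\[
\E X=2^ny,\qquad y=\prod_i\big(1-\tfrac12e^{-\lambda_i}\big)=\exp\big(-(\tfrac12+o(1))\phi n\big).
\]

Let $\sigma$ and $\sigma'$ differ on the set $I$, and put $\delta=\sum_{i\in I}p_i$. A relaxed clause is satisfied by both with probability $1-2^{1-k}+2^{-k}(1-\delta)^k$. Consequently,
\begin{equation}\label{eq:ratio}
\frac{\E X^2}{(\E X)^2}=2^{-n}\sum_{I\subseteq[n]}e^{n\kappa g(\delta)}\,\frac{Y(I)}{y^2},\qquad g(\delta)=\frac{(1-\delta)^k-2^{-k}}{1-2^{-k}}\le(1-\delta)^k .
\end{equation}
Here $Y(I)\le1$ is the mean of $2^{-u(\sigma)-u(\sigma')}$ in the Poisson process of clauses satisfied by both assignments, with the intensity multiplied by $(1-2^{-k})^{-2}$.

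Put $\lambda_i'=\lambda_i/(1-2^{-k})$. In this process, the clauses that support $i$ under $\sigma$ behave as follows, and symmetrically for $\sigma'$.
\begin{itemize}
\item If $i\notin I$, their mean number is $\lambda_i'$. Under $\sigma'$ they can only support $i$. Those that do so have mean number $\lambda_i'(1-\delta)^{k-1}$.
\item If $i\in I$, their mean number is $\lambda_i'(1-(1-\delta)^{k-1})$. Under $\sigma'$ they can only support variables in $I$. Those that do so have mean number $\lambda'_i(k-1)\delta(1-\delta)^{k-2}$.
\end{itemize}
Put $z=1-2\delta$. For uniformly random $I$, the inequality $\ln\cosh x\le|x|^s$ gives
\begin{equation}\label{eq:mgf}
\E e^{tnz}=\prod_i\cosh(tw_i)\le\exp(nM_st^s)\qquad(t\ge0).
\end{equation}
Let $h(\delta)=\delta(1+\theta^{-1}\ln(1/\delta))$, and fix $\delta_0\in(0,1/4)$ with $h\le1/8$ on $(0,\delta_0]$. We split~\eqref{eq:ratio} into four ranges.

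\emph{Range 1: $\delta\le k^{-3}$.}
The variables outside $I$ are independent of each other and of those in $I$. Each contributes a factor of at most $1-\frac34e^{-\lambda_i'}$ to $Y(I)$. By Cauchy--Schwarz, the variables in $I$ together contribute at most
\[
\prod_{i\in I}\Big(1-\tfrac34e^{-\lambda_i'(1-(1-\delta)^{k-1})}\Big)\le\prod_{i\in I}\big(\tfrac14+k^{-2}\lambda_i'\big).
\]
Also $g(\delta)\le1-(1-k^{-2})k\delta$ and $n\kappa k\delta=\sum_{i\in I}\lambda_i$. So this range contributes at most
\[
2^{-n}y^{-2}e^{\kappa n}\prod_i\Big(1-\tfrac34e^{-\lambda_i'}+e^{-(1-k^{-2})\lambda_i}\big(\tfrac14+k^{-2}\lambda_i'\big)\Big).
\]
By~\eqref{eq:laplace}, this is at most $\exp(n(\kappa-\ln2+\frac12\phi+o(\phi)))\le1$.

\emph{Range 2: $k^{-3}<\delta\le\delta_0$.}
Cover the range by $O(\ln k)$ intervals $(d/2,d]$ with $k^{-3}\le d\le\delta_0$. With $t=\theta^{-1}\ln(1/d)$ and $w_i\ge\theta$, the number of sets with $\delta\le d$ is at most $e^{tnd}\prod_i(1+e^{-tw_i})\le e^{nh(d)}$. For large $k$ we have $h(d)\le\frac18\min(1,kd)$. On the other hand, $\ln2-\kappa g(\delta)\ge\frac14\min(1,kd)$ for $\delta>d/2$. Each interval thus contributes at most $y^{-2}\exp(-nk^{-2}/8)$, which tends to zero with $n$.

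\emph{Range 3: $\delta>\delta_0$ and $z>1/k$.}
By~\eqref{eq:mgf}, these sets form a fraction $\exp(-\Omega(k^{-s/(s-1)})n)$ of all sets. Both $g(\delta)\le(1-\delta_0)^k$ and $\phi$ are exponentially small in $k$. The contribution again tends to zero.

\emph{Range 4: $z\le1/k$.}
Now $(1-\delta)^{k-2}=O(2^{-k})$. Consider the $2n$ pairs $(\sigma,i)$ and $(\sigma',i)$. For some $\rho=O(k2^{-k})$, the clauses that support a given pair have mean number at most $(1+\rho)\lambda_i$. Those that support this pair alone have mean number at least $(1-\rho)\lambda_i$.

Start with only the latter clauses, thinned to mean exactly $(1-\rho)\lambda_i$. The mean of $F=2^{-u(\sigma)-u(\sigma')}$ is then at most $y^2$. Raise the intensity of all remaining clauses linearly to its true value. A new clause that gives $j\le2$ pairs their first support multiplies $F$ by $2^j\le1+\frac32j$. Since $F$ is increasing, the Harris inequality gives
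\[
\E\big[F\,\one[(\sigma,i)\text{ is unsupported}]\big]\le e^{-(1-\rho)\lambda_i}\,\E F ,
\]
and likewise for $\sigma'$. The derivative of $\ln\E F$ is therefore at most $6\rho\sum_i\lambda_ie^{-(1-\rho)\lambda_i}$. Hence $Y(I)\le y^2\exp(O(k^22^{-k}\phi)n)$.

In this range we also have $g=((1+z)^k-1)/(2^k-1)\le4k2^{-k}\max(z,0)$. By~\eqref{eq:mgf}, the range contributes at most
\[
2\exp\big(O(k^22^{-k}\phi+k^22^{-sk})\,n\big).
\]
Since $\theta<1$ and $s>2\theta$, the exponent is $o(\phi^24^{-\gamma k})n$ for some $\gamma>0$. The lemma follows from $\Pr[X>0]\ge(\E X)^2/\E X^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
For large $k$ we have $\beta>\beta_k$, so Theorem~\ref{thm:exact} applies. The single-flip bound~\cite[Theorem~4.1]{FKRSS} says, in the limit $n\to\infty$, that $\Phi$ is unsatisfiable w.h.p.\ if
\[
r\ln(1-2^{-k})+\E\ln\big(2-e^{-krW/(2^k-1)}\big)<0 .
\]
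For $\kappa=\ln2-(\frac12-\eps)\phi$, the left side equals $-(\eps+o(1))\phi$. This proves the upper bound.

For the lower bound, take $\kappa$ as in Lemma~\ref{lem:second} and write $V=V(\Psi_{rn})$. Let $F$ be a functional of a Poisson process with intensity $\pi$, and let $\Delta_cF$ be its change upon adding the point $c$. Wu's inequality~\cite{Wu} states that
\[
\E[Fe^F]-\E[e^F]\ln\E[e^F]\le\E\Big[e^F\int\big((\Delta_cF-1)e^{\Delta_cF}+1\big)\,d\pi(c)\Big].
\]
Take $F=-tV$ with $t\ge0$. The integrand is at most $t^2/2$, and it vanishes unless $c$ is violated by a fixed optimal assignment. Such clauses have total intensity $rn2^{-k}\le n$. Integrating the resulting differential inequality gives $\E e^{-t(V-\E V)}\le e^{t^2n/2}$. Hence $\Pr[V=0]\le\exp(-(\E V)^2/(2n))$, and Lemma~\ref{lem:second} yields $\limsup e_n(r)\le2\phi2^{-\gamma k}$.

Fix $q>(1+\theta+\gamma)/\gamma$. For large $k$ we have $\chi\ge q+1$ and $D=O(k2^k)$. By Corollary~\ref{cor:repair},
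\[
r^*\ge r-O\big(k2^k\,2^{k/q}(\phi2^{-\gamma k})^{1-1/q}\big)=r-o(2^k\phi).
\]
Since $2^k\phi\to\infty$ and $\eps$ is arbitrary, the theorem follows.
\end{proof}

\section{Survey Propagation Fails for Small Exponents}\label{sec:sp}

A survey of depth one is described by the law $\mu$ of $x=\E_0f$. Put $\pi^\pm=\prod_{c\le d^\pm}(1-\prod_{j<k}x^\pm_{c,j})$, with independent samples from $\mu$. Then Definition~\ref{def:survey} gives the usual complexity
\[
\Sigma_r(\mu)=\E\ln(\pi^++\pi^--\pi^+\pi^-)-(k-1)r\,\E\ln(1-x_1\cdots x_k).
\]
The variable of a random literal has the size-biased weight $W^*$, defined by $\E g(W^*)=\E[Wg(W)]$. A law $\mu$ on $[0,1)$ solves the \emph{survey propagation equation} if
\begin{equation}\label{eq:sp}
\frac{\pi^+(1-\pi^-)}{\pi^++\pi^--\pi^+\pi^-}\sim\mu\qquad\text{when }d^\pm\sim\Po(krW^*/2).
\end{equation}
The solution is \emph{nontrivial} if it is not concentrated at zero.

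\thmsp

We will lower the complexity by inserting a second level. Instabilities of this kind were studied in~\cite{MPRT} and, rigorously, in~\cite{BSZ}. Our proof compares the information revealed at a variable and at a clause. A comparison of this type, in the opposite direction, underlies~\cite{AV}. We first need a moment bound.

\begin{lemma}\label{lem:variance}
If $\beta>\beta_k$ and $\mu$ solves~\eqref{eq:sp}, then $\xi=-\ln(1-x_1\cdots x_{k-1})$ satisfies $\E\xi^2<\infty$.
\end{lemma}

\begin{proof}
Take $s$ and $\chi>1$ as in Section~\ref{sec:sat}. Put $v(t)=\E\min(1,\xi^2/t^2)$, which tends to zero as $t\to\infty$. Given $W^*$, the variable $h=\ln(\pi^+/\pi^-)$ is a sum of $\Po(krW^*)$ copies of $\xi$ with fair signs. Truncation at $t$ and Chebyshev's inequality give
\[
\Pr[|h|>t/2]\le\E\min\big(1,4krW^*v(t)\big)\le(4kr)^{s-1}\,\E[W^s]\,v(t)^{s-1}.
\]
The ratio $x$ in~\eqref{eq:sp} satisfies $-\ln(1-x)\le\ln2+|h|$. The event $\xi>t$ requires $-\ln(1-x_j)>t$ for all $j<k$. So $\Pr[\xi>t]\le Cv(t)^\chi$ for $t\ge2$, and
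\[
v(2t)\le\tfrac14v(t)+\Pr[\xi>t]\le\tfrac14v(t)\big(1+4Cv(t)^{\chi-1}\big).
\]
It follows that $v(2^i)$ decays geometrically. The product of the last factors therefore converges, and $4^iv(2^i)=\E\min(4^i,\xi^2)$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sp}]
Let $\mu$ be a nontrivial solution. By Lemma~\ref{lem:variance}, both terms of $\Sigma_r(\mu)$ are finite. By Corollary~\ref{cor:energy}, it suffices to find a survey $f$ with $\Sigma_r(f)<\Sigma_r(\mu)$.

Let level $0$ reveal $x\sim\mu$, and let $f$ be a bit with mean $x$. Level $1$ has exponent $\zeta<1$. It shows $f$ with probability $\eps$, and nothing otherwise. Level $2$ shows $f$.

Let $B$ be one of the events $B_{\rm v}=\{\min(Q^+,Q^-)=0\}$ and $B_{\rm c}=\{f_1\cdots f_k=0\}$, and condition on level $0$. Then
\[
\M(\one_B)=\ln\E_0\one_B-\frac{1-\zeta}\zeta\,\mathcal D_\zeta(B).
\]
Here $\mathcal D_\zeta(B)$ is the R\'enyi divergence of order $\zeta$ of the law of the level-$1$ data given $B$ from its unconditional law. As $\zeta\uparrow1$, it increases to the relative entropy $\mathcal D(B)$. By monotone convergence, it suffices to show that for some $\eps$,
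\begin{equation}\label{eq:info}
\E\mathcal D(B_{\rm v})>(k-1)r\,\E\mathcal D(B_{\rm c}).
\end{equation}

Suppose that $B$ involves $a$ bits. For a set $J$ of bits, let $K_J$ be the relative entropy of their law given $B$ from their product law. Put $I_J=K_J-\sum_{j\in J}K_{\{j\}}$. Then $0\le I_J\le K_J\le-\ln\E_0\one_B$, and for a pair $J$, $I_J$ is the mutual information of its two bits given $B$. Averaging over the set of shown bits, we get
\begin{equation}\label{eq:split}
\mathcal D(B)=\eps\sum_jK_{\{j\}}+\sum_{|J|\ge2}\eps^{|J|}(1-\eps)^{a-|J|}I_J .
\end{equation}

\emph{The linear terms cancel.}
Apply the Mecke formula to $\E\sum_jK_{\{j\}}$ for $B_{\rm v}$. It equals $k(k-1)r$ times the mean of $K_{\{j\}}$ for one bit of an additional clause, at a variable of weight $W^*$. Say that this clause contributes to $Q^+$, and condition on the absence of a conflict among the other clauses. The new clause causes a conflict exactly if its $k-1$ bits equal one and the other clauses have $Q^+=0<Q^-$. The probability of the latter event is the ratio in~\eqref{eq:sp}, which has law $\mu$. This event thus plays the role of the $k$-th bit of $B_{\rm c}$. The linear terms on the two sides of~\eqref{eq:info} are therefore equal.

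\emph{The quadratic term at the variable diverges.}
For $B_{\rm c}$, the last sum in~\eqref{eq:split} has mean $O(\eps^2)$. By Fatou's lemma, \eqref{eq:info} follows once we show that $\E\sum_{|J|=2}I_J=\infty$ for $B_{\rm v}$.

We keep only the pairs formed by the first bits of two clauses of opposite signs. By the Mecke formula, they contribute $\E[(krW/2)^2I]$, where $I$ is the mutual information of the first bits of two additional clauses. Let $x,x'$ be the means of these bits, and let $y,y'$ be the products of the other means in the two clauses. If the bits take the values $i,j\in\{0,1\}$, then there is no conflict with probability
\[
T_{ij}=1-\big(1-\pi^+(1-iy)\big)\big(1-\pi^-(1-jy')\big)\le\pi^++\pi^- .
\]
We have $T_{00}T_{11}-T_{01}T_{10}=-\pi^+\pi^-yy'$. So, given $B_{\rm v}$, the covariance of the two bits has absolute value at least
\[
x(1-x)\,x'(1-x')\,yy'\,\frac{\pi^+\pi^-}{(\pi^++\pi^-)^2}.
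\]
By Pinsker's inequality, $I$ is at least the square of this number. As $\mu$ is nontrivial, there is $c>0$ with
\[
\E[I\mid W]\ge c\,\Pr\big[\,|\ln\pi^+-\ln\pi^-|\le1\ \big|\ W\big].
\]

Given $W\ge1$, the two logarithms are independent and identically distributed. Their variance is $O(W)$ by Lemma~\ref{lem:variance}. By Chebyshev's inequality, $O(\sqrt W)$ unit intervals carry half of their mass. By Cauchy--Schwarz, they fall into the same interval with probability $\Omega(W^{-1/2})$. Altogether,
\[
\E\sum_{|J|=2}I_J\ge c'\,\E\big[W^{3/2}\,\one[W\ge1]\big]=\infty,
\]
because $\beta\le5/2$.
\end{proof}

\section{Discussion of the Results}

We have located the threshold of power law random $k$-SAT for all $k\ge3$ and $\beta>\beta_k$. The two ends of the weight distribution play different roles. The lightest variables determine the second term in Theorem~\ref{thm:large}, because they are the most likely to be unsupported. This term grows exponentially in $k$, whereas it is bounded in the uniform model. The heaviest variables cause Theorem~\ref{thm:sp}. A variable of weight $w$ couples about $w^2$ pairs of clauses, and it is undecided between its two values with probability of order at least $w^{-1/2}$.

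Several questions remain open. For a given small $k$, formula~\eqref{eq:rstar} is an infimum over all depths, and we have not evaluated it numerically. We do not know whether survey propagation becomes exact for $\beta>5/2$ and large $k$. At $\beta=\beta_k$, Corollary~\ref{cor:energy} still holds, but Lemma~\ref{lem:delete} does not apply, and we leave the probability of satisfiability below $r^*$ undetermined. Finally, the small constant in~\cite{FKRSS} comes with a polynomial-time algorithm, while our proofs of satisfiability are not constructive.

\end{document}
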